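# Rank growth of elliptic curves over a positive proportion of cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be an elliptic curve. In analogy with Goldfeld's conjecture, Lemke Oliver and Thorne predicted that $\operatorname{rk}E(K)-\operatorname{rk}E(\mathbb Q)$ is $0$ for half of all cubic fields $K$ and $1$ for the other half. We prove that both values occur for a positive proportion of cubic fields whenever $E$ has full rational 2-torsion. For the value $1$, and for boundedness of the average rank, one rational point of order 2 suffices. All results are unconditional.

## 1. Introduction

Let $\mathcal F(X)$ be the set of non-Galois cubic fields $K$, up to isomorphism, with $|D_K|<X$. By Davenport and Heilbronn, $|\mathcal F(X)|\sim X/(3\zeta(3))$, and cyclic cubic fields have density zero. *Positive proportion* means positive lower density in $\mathcal F(X)$. For an elliptic curve $E/\mathbb Q$ put
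$$r_E(K)=\operatorname{rk}E(K)-\operatorname{rk}E(\mathbb Q).$$
Lemke Oliver and Thorne [LT, §1] predict that $r_E(K)=0$ and $r_E(K)=1$ each hold with density $1/2$. The weak form of this prediction asks for a positive proportion of each.

### Previous results

For quadratic fields the prediction is Goldfeld's conjecture. Its weak form for curves with a 3-isogeny is due to Kriz and Li [KL]; see also [BKLS]. Smith [Sm] deduced the full conjecture from the Birch and Swinnerton-Dyer conjecture, and the preprint [OA] announces an unconditional proof. These results concern elliptic curves over $\mathbb Q$. For cubic $K$, the number $r_E(K)$ is instead the rank of an abelian surface.

For cubic fields the following was known.

- Lemke Oliver and Thorne [LT] proved, for every $E$, that $r_E(K)>0$ for $\gg X^{1/3-\varepsilon}$ fields in $\mathcal F(X)$.
- Garcia-Fritz and Pasten [GP] obtained $r_E(K)=0$ for certain curves and families of pure cubic fields. Shnidman and Weiss [SW] proved positive-proportion results within families of radical extensions.
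- Keliher and Park [KP] fixed the quadratic resolvent and used a non-standard ordering. Under technical hypotheses they obtained $r_E(K)\le1$ with probability at least $31.95\%$.

All these sets of fields have density zero. To our knowledge, no elliptic curve was known to gain rank over a positive proportion of cubic fields, to keep its rank over a positive proportion, or to have bounded average rank over cubic fields.

### New results

**Theorem 1.1.** *Let $E/\mathbb Q$ be an elliptic curve of conductor $N$ with a rational point of order $2$.*

*(a) The average of $r_E(K)$ over $\mathcal F(X)$ is bounded as $X\to\infty$.*

*(b) The cubic fields $K$ for which*
$$r_E(K)=\operatorname{ord}_{s=1}\frac{L(E/K,s)}{L(E/\mathbb Q,s)}=1$$
*have lower density at least $\displaystyle\frac38\prod_{p\mid 2N}\frac{p^2}{3(p^2+p+1)}$.*

*(c) If $E$ is isogenous over $\mathbb Q$ to a curve with full rational $2$-torsion, then $E(K)=E(\mathbb Q)$ for a positive proportion of cubic fields $K$.*

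Part (b) comes from an explicit criterion.

**Theorem 1.2.** *Let $E$ be as above. Let $K$ be a complex cubic field of odd class number in which every prime dividing $2N$ is inert. Then $r_E(K)=1$, and $L(E/K,s)/L(E/\mathbb Q,s)$ has a simple zero at $s=1$.*

For example, $y^2=x^3-x$ has rank one over at least $1/14$ of all cubic fields, and rank zero over a positive proportion. Theorem 1.1 also applies to $X_1(15)$, whose rational points are cusps and form a cyclic group of order 4. So a positive proportion of cubic fields carry infinitely many elliptic curves with a point of order 15, and a positive proportion carry none.

We do not reach the predicted densities $1/2$, and we do not treat curves without rational 2-torsion. Part (c) makes no claim about $L$-functions.

### Method

The starting point is the idea of Bhargava, Elkies and Shnidman [BES]. They identify elements of a 3-isogeny Selmer group with orbits of binary cubic forms, and show that the average size of the group is $1+c$, where $c$ is a product of local Selmer ratios. They then restrict to subfamilies where $c$ is constant.

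In §2 we do the same for a 2-isogeny over a varying cubic field. The orbits are now pairs of ternary quadratic forms, that is, quartic fields. This proves (a). Parts (b) and (c) each need a further step.

When $c=1/2$, the count bounds the rank but produces no point. In §3 we show that a Heegner point is non-torsion, by a congruence modulo 2 with the fundamental unit of $K$. The use of Eisenstein congruences for $p$-adic logarithms of Heegner points is taken from [KL]. For a related use of odd class numbers of pure cubic fields, see [Ka].

When $c=1$, the average size is 2. For $\mathbb F_3$-vector spaces this forces half of the groups to vanish, but for $\mathbb F_2$-vector spaces it forces nothing. We get around this with a sign $\kappa$ attached to unramified Selmer classes. In §4 we prove that $\kappa=-1$ occurs with positive density, and in §5 that it obstructs rational points. The use of Burgess's method for this sign is in the spirit of [FIMR]. The use of a smaller Selmer group to break a borderline first moment resembles the correlation trick of [SW].

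## 2. Selmer groups and quartic fields

Write $R^\times/2$ for $R^\times/R^{\times2}$, and $K_v=K\otimes\mathbb Q_v$. Let $R$ be a cubic étale algebra over a field $F$, with $g(R)$ simple factors. Since 3 is odd, restriction and norm give
$$R^\times/2=F^\times/2\oplus(R^\times/2)^\circ,$$
where $\circ$ denotes the kernel of the norm. The groups $E(R)/2E(R)$, the Selmer groups below, and the exact sequences between them split in the same way.

Fix a finite set $S$ of places containing $2$ and $\infty$, and cubic étale algebras $\Sigma=(\Sigma_v)_{v\in S}$. Let $\mathcal F_\Sigma(X)$ consist of the $K\in\mathcal F(X)$ with $K_v\cong\Sigma_v$ for $v\in S$.

Choose subgroups $W_v\subset(\Sigma_v^\times/2)^\circ$ stable under $\operatorname{Aut}\Sigma_v$. Let $\operatorname{Sel}_W(K)$ be the group of $\alpha\in(K^\times/2)^\circ$ that are unramified outside $S$ and lie in $W_v$ for $v\in S$. We write $\operatorname{Sel}_0(K)$ when all $W_v$ are trivial.

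**Proposition 2.1.** *The average of $|\operatorname{Sel}_W(K)|$ over $\mathcal F_\Sigma(X)$ tends to*
$$1+\prod_{v\in S}\frac{|W_v|}{2^{g(\Sigma_v)-1}}.$$

*Proof.* Let $R$ correspond to $\rho:G_F\to S_3$. Let $\mathcal M\subset\mathbb F_2^3$ be the sum-zero subspace, a $G_F$-module through $\rho$. By Shapiro's lemma and Kummer theory,
$$H^1(F,\mathcal M)=(R^\times/2)^\circ,\qquad |\mathcal M^{G_F}|=2^{g(R)-1}.$$
Since $S_4=\mathcal M\rtimes S_3$, lifts of $\rho$ to $S_4$ are 1-cocycles. So quartic étale algebras $L$ correspond to isomorphism classes of pairs $(R,\alpha)$. Here $R$ is the cubic resolvent, and $R(\sqrt\alpha)$ is the sextic algebra of unordered pairs of roots. If $R=K$ is a non-Galois cubic field, the classes $\alpha\ne1$ correspond bijectively to the $S_4$-quartic fields with resolvent $K$.

The class $\alpha$ is trivial on a subgroup of $G_F$ exactly when that subgroup fixes one of the four roots. So $\alpha=1$ means $L\cong F\times R$. Over $\mathbb Q_p$, the class $\alpha$ is unramified exactly when inertia fixes a root. One then says that $L$ is *not overramified*. In that case the discriminants of $L$ and $R$ have the same valuation. There are $2^{g(R)-1}$ unramified classes.

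Over a local field, $R$ arises from $6/|\operatorname{Aut}R|$ homomorphisms $\rho$, and $L$ arises from $24/|\operatorname{Aut}L|$ homomorphisms to $S_4$. Each cohomology class contains $4/2^{g(R)-1}$ cocycles. Hence, for $W$ stable under $\operatorname{Aut}R$,
$$\sum_{L=(R,\alpha),\ \alpha\in W}\frac1{|\operatorname{Aut}L|}=\frac{|W|}{2^{g(R)-1}}\cdot\frac1{|\operatorname{Aut}R|}.\tag{2.1}$$

We now use the counts of Davenport–Heilbronn and Bhargava [B2] in the following form ([B3, Theorem 1.3], [BSW, Theorem 4]). Let $n=3$ or $4$. For each $v$ let $\Lambda_v$ be a set of étale $\mathbb Q_v$-algebras of degree $n$, containing for large $p$ all those of squarefree discriminant. Consider the $S_n$-fields with completions in the $\Lambda_v$ whose discriminant has prime-to-$S$ part less than $Y$. Their number is asymptotic to
$$C_S\,Y\prod_{v\in S}\Big(\sum_{L\in\Lambda_v}\frac1{|\operatorname{Aut}L|}\Big)\prod_{p\notin S}\Big(\frac{p-1}p\sum_{L\in\Lambda_p}\frac{|\operatorname{disc}L|_p}{|\operatorname{Aut}L|}\Big),$$
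where $C_S>0$ does not depend on $n$.

Apply this to the fields $K\in\mathcal F_\Sigma$, and to the quartic fields $(K,\alpha)$ with $1\ne\alpha\in\operatorname{Sel}_W(K)$. The prime-to-$S$ parts of the two discriminants agree, and the $S$-part of $D_K$ is constant. By (2.1), the local factors agree for $p\notin S$ and have ratio $|W_v|/2^{g(\Sigma_v)-1}$ for $v\in S$. The class $\alpha=1$ contributes $1$. ∎

Now let $E:y^2=x(x^2+ax+b)$ and $E':y^2=x(x^2-2ax+a^2-4b)$. Let $\phi:E'\to E$ and $\hat\phi:E\to E'$ be the usual dual 2-isogenies. Their connecting maps $\delta:E(F)\to F^\times/2$ and $\hat\delta:E'(F)\to F^\times/2$ are given by the $x$-coordinate. Over a local field, the two images are orthogonal complements under the Hilbert symbol.

Write $\operatorname{Sel}^\circ_\phi(K)$, $\operatorname{Sel}^\circ_{\hat\phi}(K)$ and $\operatorname{Sel}_2^\circ(K)$ for the norm kernels in the Selmer groups over $K$, the last being that of $E$. The usual descent sequences give
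$$r_E(K)\le\dim(E(K)/2E(K))^\circ\le\dim\operatorname{Sel}_2^\circ(K)\le\dim\operatorname{Sel}^\circ_\phi(K)+\dim\operatorname{Sel}^\circ_{\hat\phi}(K).\tag{2.2}$$

Suppose $S$ contains the primes dividing $N$. Define the Selmer ratios
$$c_v=\frac{|\delta(E(\Sigma_v))^\circ|}{2^{g(\Sigma_v)-1}},\qquad c(\phi,\Sigma)=\prod_{v\in S}c_v.$$
Thus $c(\phi,\Sigma)$ is the global Selmer ratio of [BES] over $K$, divided by the one over $\mathbb Q$. Cassels' formula [Ca], applied over both fields, gives
$$|\operatorname{Sel}^\circ_\phi(K)|=c(\phi,\Sigma)\,|\operatorname{Sel}^\circ_{\hat\phi}(K)|\qquad(K\in\mathcal F_\Sigma).\tag{2.3}$$

**Corollary 2.2.** *The average of $|\operatorname{Sel}^\circ_\phi(K)|$ over $\mathcal F_\Sigma$ is $1+c(\phi,\Sigma)$.*

This is Proposition 2.1 with $W_v=\delta(E(\Sigma_v))^\circ$. It applies equally to $\hat\phi$. There are finitely many $\Sigma$ for a given $S$, so (2.2) proves **Theorem 1.1(a)**.

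We also recover a result of Bhargava and Varma [BV].

**Corollary 2.3.** *Among complex cubic fields in which all primes of $S$ are inert, those with odd class number have lower density at least $1/2$.*

*Proof.* Here the average of $|\operatorname{Sel}_0(K)|$ is $3/2$. Suppose $K(\sqrt\alpha)/K$ is a quadratic extension unramified at all places. The norm of $\alpha$ is positive with even valuations, so it is a square. The inert primes are principal, so they split in $K(\sqrt\alpha)$. Thus $|\operatorname{Sel}_0(K)|\ge2$ whenever the class number is even. ∎

Complex cubic fields have density $3/4$. Independently, $p$ is inert with density $p^2/(3(p^2+p+1))$. So **Theorem 1.1(b) follows from Theorem 1.2.**

We record one local fact. Let $\mathbb Q_8$ be the unramified cubic extension of $\mathbb Q_2$. There is an isomorphism
$$\nu:\ (\mathbb Q_8^\times/2)^\circ\cong\mathbb Q_8^\times/\mathbb Q_2^\times\mathbb Q_8^{\times2}\ \xrightarrow{\ \sim\ }\ \mathbb F_8/\mathbb F_2,\qquad\nu(1+2a)=\bar a\quad(a\text{ integral}).\tag{2.4}$$
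The Galois group permutes the three nonzero elements transitively. So a Galois-stable subgroup has order 1 or 4.

## 3. Rank growth one: proof of Theorem 1.2

Let $K\subset\mathbb R$ be as in Theorem 1.2, with class number $h$ and fundamental unit $\epsilon>1$. The norm of $\epsilon$ is $1$, and $K_2=\mathbb Q_8$.

### 3.1. The upper bound

**Lemma 3.1.** *We have $\nu(\epsilon)\ne0$ and $r_E(K)\le1$.*

*Proof.* If $\nu(\epsilon)=0$, then $\epsilon$ is a square in $K_2$, since it has norm 1. Then $K(\sqrt\epsilon)/K$ is unramified at all places, which is impossible because $h$ is odd.

A class in $\operatorname{Sel}^\circ_\phi(K)$ or $\operatorname{Sel}^\circ_{\hat\phi}(K)$ has even valuation away from $2N$. It also has even valuation at the primes dividing $2N$, because they are inert and its norm is a square. As $h$ is odd, the class is $1$ or $\epsilon$.

By local duality over $K_2$ and over $\mathbb Q_2$, the orders of $\delta(E(K_2))^\circ$ and $\hat\delta(E'(K_2))^\circ$ have product 4. Both groups are Galois-stable, so one of them is trivial. The corresponding Selmer group cannot contain $\epsilon$. Now apply (2.2). ∎

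### 3.2. A congruence on the modular curve

Let $f=\sum a_nq^n$ be the newform of $E$. Let $m$ be the product of the primes dividing $2N$, and put $N'=Nm^2$. Removing Euler factors gives a cusp form on $\Gamma_0(N')$,
$$f^\flat=\sum_{(n,m)=1}a_nq^n=\sum_{d\mid m^2}b_df(dz),\qquad b_d\in\mathbb Z.$$
Put $\omega=f^\flat\,dq/q$. Define integers $r_d$ and a function $U$ by
$$\sum_{d\mid m^2}r_dd^{-s}=\prod_{p\mid m}(1-p^{-s})(p-p^{-s}),\qquad U(z)=\prod_{d\mid m^2}\Delta(dz)^{r_d}.$$
Since $\sum r_d=\sum dr_d=0$, the function $U$ is a modular unit on $X_0(N')$ with expansion in $1+q\mathbb Z[[q]]$. From $\log\Delta=\log q-24\sum\sigma_{-1}(n)q^n$ we get
$$\log U=-24m\sum_{(n,m)=1}\sigma_{-1}(n)q^n,\qquad\eta:=-\frac1{24m}\frac{dU}U=\sum_{(n,m)=1}\sigma_1(n)q^n\,\frac{dq}q.$$
For primes $\ell\nmid m$ the order of $E(\mathbb F_\ell)$ is even, so $a_\ell\equiv1+\ell\pmod2$. By the Hecke recursions,
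$$\omega-\eta\in2\mathbb Z[[q]]\,dq/q.\tag{3.1}$$

Let $\mathcal R$ be the integral closure of $\mathbb Z[j]$ in $\mathbb Q(X_0(N'))=\mathbb Q(j(z),j(N'z))$. Then $\mathcal Y=\operatorname{Spec}\mathcal R$ is the coarse moduli scheme of elliptic curves $A$ with a cyclic subgroup $C$ of order $N'$. Since $\mathbb Z((q))$ is normal, $\mathcal R\subset\mathbb Z((q))$. Let $\mathfrak P$ be the kernel of $\mathcal R\to\mathbb F_2((q))$.

We use the following fact from [KM, Chapters 8 and 13]. The points $(A,C)$ in characteristic 2 with $A$ ordinary and the 2-part of $C$ connected are smooth points of $\mathcal Y/\mathbb Z$. They all lie on the component $V(\mathfrak P)$ of the fibre, which is the one containing the Tate curve. (These $A$ have only the automorphisms $\pm1$, so passing to the coarse scheme preserves smoothness.)

Let $\mathbb W$ be the ring of Witt vectors of $\overline{\mathbb F}_2$. Call $x\in\mathcal Y(\mathbb W)$ *multiplicative* if it reduces to such a point. Let $\log_\omega$ be the 2-adic logarithm on $J_0(N')$ attached to $\omega$. Let $\log_2$ be the 2-adic logarithm on the multiplicative group, with $\log_22=0$.

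**Lemma 3.2.** *If $x$ is multiplicative, then*
$$\log_\omega([x]-[\infty])\equiv-\frac1{24m}\log_2U(x)\pmod{2\mathbb W}.$$

*Proof.* As $4\mid N'$, the map $z\mapsto z+\frac12$ induces an involution $\iota$ of $X_0(N')$. It acts on expansions by $q\mapsto-q$, so it is defined over $\mathbb Q$ and fixes $\infty$. Only odd powers of $q$ occur in $f^\flat$ and $\log U$. Hence
$$\iota^*\omega=-\omega,\qquad U\circ\iota=U^{-1}.$$
By the modular equation of level 4, $j(z+\frac12)$ is integral over $\mathbb Z[j]$. So $\iota$ preserves $\mathcal R$, and it acts trivially on $\mathcal R/\mathfrak P$. Therefore $x$ and $\iota x$ have the same reduction. Write the completed local ring of $\mathcal Y_{\mathbb W}$ there as $\mathbb W[[t]]$, with $t(x)=0$. Then $t(\iota x)\in2\mathbb W$.

Let $\xi$ be a regular differential on $\mathcal Y_{\mathbb Q}$ with expansion in $\mathbb Z[[q]]\,dq/q$. Since $q\,dj/dq$ is a unit of $\mathbb Z((q))$, the function $\xi/dj$ has an integral expansion. It therefore lies in the valuation ring $\mathcal R_{\mathfrak P}$. So $\xi$ has no polar divisor through our smooth point, and $\xi\in\mathbb W[[t]]\,dt$. In the same way, $U\in\mathbb W[[t]]^\times$.

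Because $2^n/n\in2\mathbb Z_2$ for all $n\ge1$, termwise integration gives
$$I(\xi):=\frac12\int_{\iota x}^x\xi\ \in\mathbb W.$$
By (3.1) we may take $\xi=(\omega-\eta)/2$. Thus $I(\omega)\equiv I(\eta)\pmod{2\mathbb W}$.

By the Néron mapping property, $y\mapsto[y]-[x]$ maps $\operatorname{Spf}\mathbb W[[t]]$ into the formal group of the Néron model of $J_0(N')$. The pullback of the formal logarithm is a primitive of $\omega$. Hence
$$I(\omega)=\tfrac12\log_\omega([x]-[\iota x])=\log_\omega([x]-[\infty]).$$
Similarly $I(dU/U)=\frac12\log_2\big(U(x)/U(\iota x)\big)=\log_2U(x)$. ∎

### 3.3. Heegner points and the fundamental unit

Let $k=\mathbb Q(\sqrt{D_K})$, and let $\mathcal O\subset k$ be the order of discriminant $D_K$. Then $\mathcal O^\times=\{\pm1\}$. By Hasse [Ha], the Galois closure $\tilde K=Kk$ lies in the ring class field $H_{\mathcal O}$. It is cut out by a primitive cubic character $\chi$ of $\operatorname{Pic}\mathcal O$, and $\zeta_K(s)=\zeta(s)L(s,\chi)$.

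Each $p\mid m$ is inert in $K$. Hence $p\nmid D_K$, and $p\mathcal O=\mathfrak p\bar{\mathfrak p}$ with $\chi(\mathfrak p)\ne1$. Choose one $\mathfrak p$ for each $p\mid m$, and put $\mathfrak n_d=\prod\mathfrak p^{v_p(d)}$ for $d\mid N'$. For $\mathfrak a\in\operatorname{Pic}\mathcal O$ let
$$x_{\mathfrak a}=(\mathbb C/\mathfrak a,\ \mathfrak n_{N'}^{-1}\mathfrak a/\mathfrak a)\in X_0(N')(H_{\mathcal O}).$$
Define $y_{\mathfrak a}\in X_0(N)(H_{\mathcal O})$ in the same way using $\mathfrak n_N$. The Artin symbol of $\mathfrak b$ sends $x_{\mathfrak a}$ to $x_{\mathfrak a\mathfrak b^{-1}}$.

Embed $H_{\mathcal O}(\mu_3)$ in $\mathbb W[1/2]$ by a place above $\mathfrak n_2$. Each $\mathbb C/\mathfrak a$ has potentially good ordinary reduction there, with connected $\mathfrak n_2$-power torsion. So every $x_{\mathfrak a}$ is multiplicative.

**Lemma 3.3.** *The number $-\frac1{24m}\sum_{\mathfrak a}\chi(\mathfrak a)\log_2U(x_{\mathfrak a})$ is a unit of $\mathbb W$.*

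*Proof.* Let $\tau$ run over $\operatorname{Gal}(\tilde K/k)$. In $H_{\mathcal O}^\times\otimes\mathbb Q(\mu_3)$ consider
$$u=\sum_{\mathfrak a}U(x_{\mathfrak a})\otimes\chi(\mathfrak a),\qquad e=\sum_\tau\tau\epsilon\otimes\bar\chi(\tau).$$
If $\gamma$ is the norm of $U(x_{\mathcal O})$ to $\tilde K$, then $u=\sum_\tau(\tau\gamma/\gamma)\otimes\bar\chi(\tau)$. The functions $(\Delta(dz)/\Delta(z))^{\pm1}$ are integral over $\mathbb Z[1/d][j]$ [La, Chapter 12], so $\gamma$ is a unit away from $m$. The primes of $\tilde K$ above $m$ are fixed by each $\tau$. Hence $\tau\gamma/\gamma$ is a unit.

The unit group of $\tilde K$ has rank 2, and each nontrivial character of $\operatorname{Gal}(\tilde K/k)$ occurs in it once. So $u$ and $e$ lie in the same line over $\mathbb Q(\mu_3)$. We find their ratio by applying $\log|\cdot|$, extended linearly. This map sends $e$ to $\frac32\log\epsilon$.

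For a lattice $\Lambda$ put $\Phi(\Lambda)=\log(\operatorname{covol}(\Lambda)^6|\Delta(\Lambda)|)$, which is invariant under homothety. Kronecker's limit formula for primitive ring class characters (Dedekind, Meyer [Me]) and the class number formula for $K$ give
$$\sum_{\mathfrak a}\chi(\mathfrak a)\Phi(\mathfrak a)=-12L'(0,\chi)=-12h\log\epsilon.$$
Up to an additive constant independent of $\mathfrak a$, we have $\log|U(x_{\mathfrak a})|=\sum_dr_d\Phi(\mathfrak n_d^{-1}\mathfrak a)$. So $u$ is sent to $-12h\Pi\log\epsilon$, where
$$\Pi=\sum_dr_d\chi(\mathfrak n_d)=\prod_{p\mid m}(1-\chi(\mathfrak p))(p-\chi(\mathfrak p)).$$
Therefore $u=-8h\Pi e$. Applying $\log_2$, the number in the lemma equals
$$\frac{2h\Pi}{3m}\cdot\sum_\tau\bar\chi(\tau)\,\tfrac12\log_2(\tau\epsilon).$$
The first factor is a 2-adic unit, because $h$ is odd, $2\,\|\,m$, and each $\chi(\mathfrak p)$ is a primitive cube root of unity.

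For the second factor, write $\epsilon^7=1+2a$ in $\mathbb Q_8$. Then $\frac12\log_2\epsilon\equiv a+a^2\pmod2$. By Lemma 3.1, $\bar a\notin\mathbb F_2$. So $b=\bar a+\bar a^2\in\mathbb F_8$ is nonzero of trace zero, and hence $b\notin\mathbb F_2$. For some primitive cube root of unity $\zeta$, the second factor reduces to
$$b+\zeta b^2+\zeta^2b^4=(b+b^4)+\zeta(b^2+b^4).$$
This is nonzero, because $\zeta\notin\mathbb F_8$ and $b^2\ne b^4$. ∎

*Proof of Theorem 1.2.* By Lemmas 3.2 and 3.3,
$$\sum_{\mathfrak a}\chi(\mathfrak a)\log_\omega([x_{\mathfrak a}]-[\infty])\ne0.\tag{3.2}$$
Let $\pi:X_0(N)\to E$ be a modular parametrization with $\pi(\infty)=0$. Let $\log_E$ be the logarithm for the differential on $E$ that pulls back to $f\,dq/q$.

For $d\mid m^2$, the map $\beta_d:X_0(N')\to X_0(N)$ given by $z\mapsto dz$ sends $\infty$ to $\infty$ and $x_{\mathfrak a}$ to $y_{\mathfrak n_d^{-1}\mathfrak a}$. Also $\omega=\sum(b_d/d)\beta_d^*(f\,dq/q)$. So the sum in (3.2) equals
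$$\Big(\sum_d\frac{b_d}d\chi(\mathfrak n_d)\Big)\sum_{\mathfrak a}\chi(\mathfrak a)\log_E\pi(y_{\mathfrak a}).$$
It follows that $P_\chi=\sum_{\mathfrak a}\pi(y_{\mathfrak a})\otimes\chi(\mathfrak a)$ is a nonzero $\chi$-eigenvector in $E(\tilde K)\otimes\mathbb Q(\mu_3)$. Hence the two-dimensional irreducible representation of $S_3$ occurs in $E(\tilde K)\otimes\mathbb C$. Its multiplicity is $r_E(K)$, so $r_E(K)=1$ by Lemma 3.1.

Finally, $L(E/K,s)/L(E/\mathbb Q,s)=L(E/k,\chi,s)$. All primes dividing $N$ split in $k$ and are prime to the conductor of $\chi$. Under these hypotheses the function vanishes at $s=1$, and the Gross–Zagier formula [CST, Theorem 1.1] says that its derivative there is a nonzero multiple of the Néron–Tate height of $P_\chi$. So the zero is simple. ∎

## 4. A twisted count of quartic fields

Let $\alpha\in\operatorname{Sel}_0(K)$. The extension $K(\sqrt\alpha)/K$ is unramified at all places, so it defines a character $\psi_\alpha:\operatorname{Cl}(K)\to\{\pm1\}$. This character is trivial on the primes above $S$. Write $(\alpha)=\mathfrak a^2$ and put
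$$\kappa(\alpha)=\psi_\alpha(\mathfrak a).$$
This depends only on $\alpha$ modulo squares.

**Theorem 4.1.** *For every $S$ and $\Sigma$ as in §2, and all large $X$, there are $\gg X$ pairs $(K,\alpha)$ with $K\in\mathcal F_\Sigma(X)$, $\alpha\in\operatorname{Sel}_0(K)$ and $\kappa(\alpha)=-1$.*

Enlarging $S$ and extending $\Sigma$ only strengthens the statement. So we may assume that $S$ contains all primes below a large absolute constant.

### 4.1. Pencils of conics

Represent a pair of integral ternary quadratic forms by a symmetric $3\times3$ matrix $M=(l_{ij})$ of integral linear forms in $x,y$, with even diagonal. These matrices form a lattice $V(\mathbb Z)\subset\mathbb Z^{12}$, acted on by $G(\mathbb Z)=\mathrm{GL}_2(\mathbb Z)\times\mathrm{SL}_3(\mathbb Z)$. In this section $f=\det M$, a binary cubic form. We use two results of Bhargava.

**(B1)** [B1] Each $M$ defines a quartic ring $\mathcal Q(M)$ of discriminant $\operatorname{disc}M=\operatorname{disc}(f/2)$, a polynomial of degree 12. If this is nonzero, then $\mathcal Q(M)\otimes\mathbb Q$ is the algebra of the four base points of the pencil of conics, and its cubic resolvent is defined by $f$. The same holds over $\mathbb Z_p$ and $\mathbb R$, and every quartic ring arises. A maximal quartic order over $\mathbb Z$ arises from exactly one $G(\mathbb Z)$-orbit.

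**(B2)** [B2, §3, especially Proposition 23] The condition that $\mathcal Q(M)$ be maximal and not overramified at $p$ depends on $M\bmod p^2$, and fails with density $O(p^{-2})$. The number of orbits that fail it, define $S_4$-fields, and have $|\operatorname{disc}M|<X$ is $O(X/p^2)$, uniformly in $p$.

Let $Q_1,Q_2,Q_3$ be the cofactors of the third row of $M$. They are binary quadratic forms, and $f=\sum l_{3i}Q_i$. Define
$$T=\det(Q_1,Q_2,Q_3),$$
the determinant of their $3\times3$ matrix of coefficients. It has degree 6 and *does not involve $l_{33}$*.

Let $c_1,c_2,c_3\in\mathbb Z^4$ be the columns of the first two rows of $M$. The definition of $T$ makes sense for any three such columns, and a linear substitution $g$ of the columns multiplies $T$ by $(\det g)^2$. In particular, $T$ is a quadratic form in $c_3$ whose radical contains $c_1$ and $c_2$.

Work for a moment over an algebraically closed field of characteristic not 2, and suppose that $l_{11},l_{12},l_{22}$ span the space of linear forms. The upper left block is then a line in the plane of binary quadratic forms, either transverse or tangent to the discriminant conic. After changing $(x,y)$ and the first two basis vectors, the first two rows become
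$$\begin{pmatrix}x&0&u\\0&y&w\end{pmatrix}\ \text{ with }T=\pm w_1u_2,\qquad\text{or}\qquad\begin{pmatrix}x&y&u\\y&0&w\end{pmatrix}\ \text{ with }T=\pm w_1^2,\tag{4.1}$$
where $u=u_1x+u_2y$ and $w=w_1x+w_2y$. The second case occurs only on a hypersurface. In both cases, $T=0$ if and only if the $Q_i$ have a common zero.

Let $\mathcal Z$ be the locus where $l_{11},l_{12},l_{22}$ fail to span, or where all four partial derivatives of $T$ with respect to $c_3$ vanish. By (4.1), $\mathcal Z$ has codimension at least 2. For $p\notin S$, call $M$ *good at $p$* if:

1. $\mathcal Q(M)$ is maximal and not overramified at $p$;
2. $M\bmod p\notin\mathcal Z$;
3. $p^2\nmid T$.

These are conditions modulo $p^2$, and they fail with density $O(p^{-2})$. Conditions 2 and 3 involve only the first two rows.

### 4.2. The sieve

Choose a residue class modulo an integer $q_0$, divisible by exactly the primes of $S$, with the following property. On this class, for each prime $p\in S$, the ring $\mathcal Q(M)\otimes\mathbb Z_p$ is the maximal order of $\mathbb Q_p\times\Sigma_p$, and $v_p(T)$ is finite and constant. Choose a small closed cube $\Omega\subset V(\mathbb R)$ on which $T\cdot\operatorname{disc}\ne0$ and $\mathcal Q(M)\cong\mathbb R\times\Sigma_\infty$. Both choices are possible because the conditions on $\mathcal Q(M)$ are open and nonempty.

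Let $\mathcal A(H)$ be the set of points of the residue class in $H\Omega$. On it, $|T|\asymp H^6$ and $|\operatorname{disc}M|\asymp H^{12}$. Since $G(\mathbb R)$ has open orbits and finite stabilizers on $\{\operatorname{disc}\ne0\}$, only finitely many $g\in G(\mathbb Z)$ satisfy $g\Omega\cap\Omega\ne\emptyset$. So each orbit meets $\mathcal A(H)$ in $O(1)$ points. By Hilbert irreducibility, all but $o(H^{12})$ points of $\mathcal A(H)$ define $S_4$-fields.

Let $\mathcal A_Y(H)$ be the subset of points that are good at all $p\le Y$ outside $S$. Let $\mathcal G(H)$ be the subset of points that are good at all $p\notin S$ and define $S_4$-fields.

**Lemma 4.2.** *For large $Y$ we have $|\mathcal A_Y(H)\smallsetminus\mathcal G(H)|\ll H^{12}/Y+o(H^{12})$, with an implied constant independent of $Y$. Consequently $|\mathcal G(H)|\gg H^{12}$.*

*Proof.* By (B2), condition 1 fails at some $p>Y$ for $O(H^{12}/Y)$ of the points that define $S_4$-fields. Ekedahl's sieve [B3, Theorem 3.3] says that $O(H^{12}/Y+H^{11})$ points of $H\Omega$ reduce into a fixed subscheme of codimension 2 modulo some $p>Y$. This handles condition 2.

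It remains to count the points that satisfy condition 2 at all $p\notin S$ and have $p^2\mid T$ for some $p>Y$. Here $p\ll H^3$. For such a point, let $e$ be the index of $\mathbb Zc_1+\mathbb Zc_2+\mathbb Zc_3$ in its saturation. If the $c_i$ are dependent modulo a prime, then $M$ lies on $\mathcal Z$ modulo that prime. So $e$ is composed of primes of $S$. Since $e^2\mid T$, we get $e=O(1)$.

Fix $c_1,c_2,l_{33}$ and $p$. As a function of $c_3$, the form $T$ factors through a quotient of $\mathbb Z^4$ of rank 2. If some $c_3$ is to be counted, this binary form has a simple zero modulo $p$. By Hensel's lemma, $T=\lambda_1\lambda_2$ over $\mathbb Z_p$, where the linear forms $\lambda_i$ are independent modulo $p$ and vanish on $c_1,c_2$. By condition 2, every counted $c_3$ lies in one of the two lattices
$$\Gamma_i=\{c\in\mathbb Z^4:p^2\mid\lambda_i(c)\}.$$
Each has index $p^2$ and contains $c_1,c_2$.

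Suppose that $c_1,c_2$ and the counted vectors in $\Gamma_i$ span $\mathbb R^4$. Then $\Gamma_i$ has four independent vectors of length $O(H)$, so it has $O(H^4/p^2)$ vectors of that length.

Otherwise, all the counted vectors in $\Gamma_i$ lie in the hyperplane spanned by $c_1,c_2$ and any one of them, $c_3$. The integer points of this hyperplane form a lattice of covolume $|c_1\wedge c_2\wedge c_3|/e$. This is $\gg H^3$, because $T\ne0$ on the compact set $\Omega$. The lattice has three independent vectors of length $O(H)$, so it has $O(1)$ vectors of that length.

Summing over $c_1,c_2,l_{33}$ and $p$ gives
$$\ll H^8\sum_{Y<p\ll H^3}\Big(\frac{H^4}{p^2}+1\Big)\ll\frac{H^{12}}Y+H^{11}.$$
(This lattice argument follows Greaves [Gr].)

Finally, $S$ contains the small primes, so the product over $p\notin S$ of the densities of good points is positive. Taking $Y$ large gives $|\mathcal G(H)|\gg H^{12}$. ∎

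### 4.3. The sign is a Jacobi symbol

Suppose $M$ satisfies conditions 2 and 3 at all $p\notin S$. Let $Z\subset\mathbb P^1_{\mathbb Z[1/S]}$ be the subscheme $Q_1=Q_2=Q_3=0$. It has no point above $p$ if $p\nmid T$.

Let $p\mid T$ with $p\notin S$. The $Q_i$ span a sublattice of index $p$ in the binary quadratic forms over $\mathbb Z_p$. By (4.1) they have a common zero modulo $p$. Their reductions span a plane, so this zero $z_p$ is unique, and hence rational. The span of the $Q_i$ therefore consists of all forms that vanish at $z_p$ modulo $p$. These generate the maximal ideal of $z_p$. So above $p$, the scheme $Z$ is the reduced point $z_p$.

Represent $z_p$ by a vector in $\mathbb F_p^2$. The first two rows of $M(z_p)$ have rank at most one, and the upper left block is nonzero by condition 2. After a change of the first two basis vectors,
$$M(z_p)=\begin{pmatrix}a_p&0&b_p\\0&0&0\\b_p&0&l_{33}(z_p)\end{pmatrix},\qquad a_p\ne0.\tag{4.2}$$
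Here $z_p,a_p,b_p$ depend only on the first two rows of $M$. Define
$$J(M)=\prod_{p\mid T,\ p\notin S}\left(\frac{b_p^2-a_p\,l_{33}(z_p)}p\right).$$
Put $J(M)=0$ if condition 2 or 3 fails at some $p\notin S$.

**Lemma 4.3.** *Let $M\in\mathcal G(H)$, and let $(K,\alpha)$ correspond to its quartic field. Then $K\in\mathcal F_\Sigma$, $\alpha\in\operatorname{Sel}_0(K)$ and $\kappa(\alpha)=J(M)$.*

*Proof.* The first two assertions follow from the local conditions and the dictionary in the proof of Proposition 2.1. Since $\psi_\alpha$ is trivial on primes above $S$, we may work with ideals of $\mathcal O_K[1/S]$.

By condition 1, $\operatorname{disc}f$ and $D_K$ have the same valuation at each $p\notin S$. So the cubic ring of $f$ is maximal away from $S$, and the scheme $f=0$ in $\mathbb P^1_{\mathbb Z[1/S]}$ is $\operatorname{Spec}\mathcal O_K[1/S]$ (see [Wo]). At each closed point of this scheme, $M$ has rank exactly 2. Otherwise $f=\det M$ would lie in the square of the maximal ideal, contradicting regularity.

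Let $\theta=(x_0,y_0)\in K^2$ be a nonzero root of $f$, and let $\mathfrak c=(x_0,y_0)$ be the fractional ideal it generates. The conic $M(\theta)$ is a pair of lines, each through two base points. So these lines are defined over $K(\sqrt\alpha)$. It follows that $\alpha$ is represented by the negative of any nonzero principal $2\times2$ minor of $M(\theta)$.

The adjugate $(C_{ij})$ of $M(\theta)$ is symmetric of rank one, with $C_{3i}=Q_i(\theta)$. Its entries generate $\mathfrak c^2$, because $M$ has rank 2 at every closed point. The $Q_i(\theta)$ generate $\mathfrak c^2\mathfrak d$, where $\mathfrak d$ is the ideal of the subscheme $Z$ of $\{f=0\}$. The relations $Q_i(\theta)Q_j(\theta)=Q_3(\theta)C_{ij}$ now give
$$(Q_3(\theta))=(\mathfrak c\mathfrak d)^2.$$
Taking $\alpha=-Q_3(\theta)$, we get $\kappa(\alpha)=\psi_\alpha(\mathfrak c)\psi_\alpha(\mathfrak d)$.

Let $\mathfrak D$ be the different of $K$. The element $f_x(\theta)/y_0=-f_y(\theta)/x_0$ generates $\mathfrak c\mathfrak D$. To check this at a given prime, scale $\theta$ so that one coordinate is 1 and the other is integral; it is then the usual formula for the different. By Hecke's theorem [He, Theorem 176], the class of $\mathfrak D$ is a square in $\operatorname{Cl}(K)$. So $\psi_\alpha(\mathfrak c)=1$.

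Finally, $\mathfrak d$ is the product of the degree-one primes $z_p$. At such a prime, after scaling $\theta$ as above, some principal $2\times2$ minor is a unit. So the prime splits in $K(\sqrt\alpha)$ exactly when the conic (4.2) splits into lines over $\mathbb F_p$. This happens exactly when $b_p^2-a_pl_{33}(z_p)$ is a square. Thus $\psi_\alpha(\mathfrak d)=J(M)$. ∎

### 4.4. A short character sum

Summing $J(M)$ over $l_{33}$ gives a character sum with about $H^2$ terms, to a modulus of size $H^6$. This is within reach of Burgess's method [Bu]. For prime moduli, general sums of this shape are treated in [AS]. Our moduli are composite, but they have a property that makes the proof short.

**Lemma 4.4.** *Let $t\ll H^6$ be odd and squarefree, and let $z\in(\mathbb Z/t)^2$ be nonzero modulo each prime factor of $t$. Suppose that no nonzero integral binary quadratic form with coefficients at most $H^{19/10}$ in absolute value vanishes at $z$. Let $n$ run over the integral linear forms whose coefficients lie in a box $\mathcal B$ with sides $O(H)$. Then, for every $\gamma$,*
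$$\mathcal S:=\sum_{n\in\mathcal B}\left(\frac{n(z)+\gamma}t\right)\ll H^{2-1/200}.$$

*Proof.* Put $B=\lfloor H^{1/10}\rfloor$. Let $\mathcal D$ be the set of primitive linear forms $m$ with coefficients in $[1,H^{4/5}]$ and with $m(z)$ invertible modulo $t$. For $d\mid t$, the number of forms in $[1,R]^2$ with $d\mid m(z)$ is $R^2/d+O(R)$. Möbius inversion therefore gives $|\mathcal D|\gg H^{8/5-\varepsilon}$.

Replacing $n$ by $n+jm$, with $1\le j\le B$ and $m\in\mathcal D$, changes $\mathcal S$ by $O(H^{19/10})$. Averaging over $j$ and $m$ gives
$$|\mathcal S|\le\frac1{B|\mathcal D|}\sum_{w\bmod t}\varrho(w)|F(w)|+O(H^{19/10}),\qquad F(w)=\sum_{j=1}^B\Big(\frac{w+j}t\Big).$$
Here $\varrho(w)$ counts the $(n,m)\in\mathcal B\times\mathcal D$ with $n(z)+\gamma\equiv w\,m(z)$. Clearly $\sum\varrho(w)\ll H^2|\mathcal D|$.

We claim that also $\sum\varrho(w)^2\ll H^2|\mathcal D|$. Fix $m,m'\in\mathcal D$, and let $(u,u')$ be the difference of two solutions $(n,n')$ of
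$$(n(z)+\gamma)m'(z)\equiv(n'(z)+\gamma)m(z)\pmod t.$$
The quadratic form $um'-u'm$ vanishes at $z$ and has coefficients $O(H^{9/5})$. So it is zero for large $H$. If $m=m'$, then $u=u'$, which allows $O(H^2)$ solutions. If $m\ne m'$, the two forms are not proportional, so $(u,u')$ is an integer multiple of $(m,m')$. This allows $O(H/|m|)$ solutions. Since $\sum_mH/|m|\ll H^{9/5}$, the claim follows.

Next expand $\sum_wF(w)^{60}$ as a sum over tuples $(j_1,\dots,j_{60})$. There are $O(B^{30})$ tuples in which no value occurs exactly once, and each contributes at most $t$. If, say, $j_1$ occurs exactly once, then Weil's bound and the Chinese remainder theorem bound the sum over $w$ by
$$O\Big(t^{1/2+\varepsilon}\prod_{i>1}\gcd(t,j_i-j_1)^{1/2}\Big).$$
As $\sum_{1\le j\le B}\gcd(t,j)\ll Bt^\varepsilon$, we obtain
$$\sum_wF(w)^{60}\ll tB^{30}+t^{1/2+\varepsilon}B^{60}\ll B^{60}H^{3+\varepsilon}.$$

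Hölder's inequality gives $\sum\varrho|F|\le(\sum\varrho)^{58/60}(\sum\varrho^2)^{1/60}(\sum F^{60})^{1/60}$. Hence
$$|\mathcal S|\ll H^2\left(\frac{H^{3+\varepsilon}}{H^2|\mathcal D|}\right)^{1/60}+H^{19/10}\ll H^{2-1/100+\varepsilon}.\qquad∎$$

### 4.5. Proof of Theorem 4.1

Fix $Y$. The set $\mathcal A_Y(H)$ is cut out of $H\Omega$ by residue classes modulo $q=q_0\prod_{p\le Y,\,p\notin S}p^2$. Fix one class, and fix the first two rows of $M$. We may assume that they satisfy conditions 2 and 3 at all $p\notin S$, since otherwise $J(M)=0$. Then $l_{33}=l_0+qn$, where $n$ runs over a box with sides $O(H)$.

Let $t$ be the largest divisor of $T$ prime to $q$. It is odd and squarefree, and $t\asymp_YH^6$. Combine the $z_p$ for $p\mid t$ into a vector $z$ modulo $t$. Since $qa_p\not\equiv0\pmod p$ for $p\mid t$, we have
$$J(M)=\sigma\left(\frac{n(z)+\gamma}t\right),$$
where $\sigma\in\{0,\pm1\}$ and $\gamma$ do not depend on $n$.

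We check the hypothesis of Lemma 4.4. Let $P$ be a quadratic form with coefficients at most $H^{19/10}$ that vanishes at $z$. All the $Q_i$ vanish at $z$ too, so $t$ divides each $\det(P,Q_i,Q_j)$. These determinants are $O(H^{59/10})$, so they vanish for large $H$. Since the $Q_i$ are linearly independent, $P=0$.

There are $O(H^{10})$ choices for the first two rows. So Lemma 4.4 gives
$$\sum_{M\in\mathcal A_Y(H)}J(M)\ll_YH^{12-1/200}.$$
Letting $H\to\infty$ and then $Y\to\infty$, Lemma 4.2 shows that $\sum_{M\in\mathcal G(H)}J(M)=o(H^{12})$.

By Lemmas 4.2 and 4.3, $\kappa=-1$ for $\gg H^{12}$ points of $\mathcal G(H)$. Their quartic rings are maximal, so by (B1) each pair $(K,\alpha)$ arises $O(1)$ times. Also $|D_K|\ll H^{12}$. Taking $H$ to be a small multiple of $X^{1/12}$ proves the theorem. ∎

## 5. No rank growth: proof of Theorem 1.1(c)

There are only finitely many cubic fields $K$ with $r_E(K)=0$ and $E(K)\ne E(\mathbb Q)$ [LT, Lemma 3.6]. So it suffices to prove that $r_E(K)=0$ for a positive proportion. This is invariant under isogeny, so we may assume
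$$E:\ y^2=x(x-A)(x-B),\qquad A,B\in\mathbb Z,\quad0<A<B.$$
Let $S$ consist of $\infty$ and the primes dividing $2AB(B-A)$.

**Lemma 5.1.** *There are a $2$-isogeny $\phi:E'\to E$ and algebras $\Sigma$ with $c(\phi,\Sigma)=1$.*

*Proof.* At odd $p\in S$ we take $\Sigma_p$ to be the unramified cubic field, unless stated otherwise. Then $c_p=1$. The choice $\Sigma_\infty=\mathbb R\times\mathbb C$ gives $c_\infty=1/2$. If $\Sigma_p=\mathbb Q_p\times F$ with $F$ a quadratic field, then $c_p=|\delta(E(F))|/2$.

*Case 1: $B=2A$.* Use the model $y^2=x^3-A^2x$, with $E':y^2=x^3+4A^2x$. Over $F=\mathbb Q_2(i)$, these curves are isomorphic by a map that multiplies $x$ by the square $(1+i)^2$. So $\delta(E(F))$ is its own orthogonal complement in $F^\times/2$, a group of order 16. Thus $\Sigma_2=\mathbb Q_2\times F$ gives $c_2=2$. Take $\Sigma_\infty=\mathbb R\times\mathbb C$.

From now on assume $B\ne2A$. Let $\delta$ be the $x$-coordinate in the original model, and take $\Sigma_2=\mathbb Q_8$. By (2.4), $c_2\in\{1,4\}$.

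*Case 2: $c_2=4$.* The map $\delta$ is trivial on $E(\mathbb R)$. So $\Sigma_\infty=\mathbb R^3$ gives $c_\infty=1/4$, as required.

*Case 3: $c_2=1$, and $v_p(A)\ne v_p(B)$ for some odd $p$.* At $p$, the curve $E$ is a quadratic twist of a curve with multiplicative reduction on which $(0,0)$ reduces to the node. Choose a quadratic field $F/\mathbb Q_p$ over which $E$ is a Tate curve, with $E(F)=F^\times/q^{\mathbb Z}$. Then $(0,0)$ corresponds to a square root $q'\in F$ of $q$, and $\phi$ is the squaring map $F^\times/q'^{\mathbb Z}\to F^\times/q^{\mathbb Z}$. Its cokernel has order 4. So $\Sigma_p=\mathbb Q_p\times F$ gives $c_p=2$. Take $\Sigma_\infty=\mathbb R\times\mathbb C$.

The only remaining possibility is that $c_2=1$ and $B=2^nA$ with $n\ge2$. We show that it does not occur. Let $(A\xi,y)\in E(\mathbb Q_8)$ with $y\ne0$. The equation of $E$ gives $\nu(\xi(\xi-1)(\xi-2^n))=0$, that is,
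$$\nu(1-\xi)=\nu(1-2^n/\xi).$$
The left side vanishes if $v_2(\xi)\ge2$, and the right side vanishes if $v_2(\xi)\le n-2$. Otherwise $n=2$ and $\xi=2u$ with $u$ a unit. The equation then says $\bar u+\bar u^{-1}\in\mathbb F_2$, so $\bar u\in\mathbb F_4\cap\mathbb F_8=\mathbb F_2$. In every case $\nu(x-A)=0$.

The 2-descent map $(x,x-A)$ is injective on $(E(\mathbb Q_8)/2E(\mathbb Q_8))^\circ$, which has order $32/8=4$. Its second coordinate is trivial on this group, so $\delta$ is injective there. Hence $c_2=4$, a contradiction. ∎

**Lemma 5.2.** *Suppose that $\operatorname{Sel}^\circ_\phi(K)$ and $\operatorname{Sel}^\circ_{\hat\phi}(K)$ both have order $2$, and that some $\alpha\in\operatorname{Sel}_0(K)$ has $\kappa(\alpha)=-1$. Then $r_E(K)=0$.*

*Proof.* Let $\{e_1,e_2,e_3\}=\{0,A,B\}$. Identify $H^1(K,E[2])$ with the triples in $K^\times/2$ of product 1, so that the descent map is $(x-e_1,x-e_2,x-e_3)$. The triples
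$$(1,\alpha,\alpha),\qquad(\alpha,1,\alpha),\qquad(\alpha,\alpha,1)$$
are trivial at the places above $S$ and unramified elsewhere. So they lie in $\operatorname{Sel}_2^\circ(K)$. By (2.2), they are all of its nontrivial elements.

Suppose $r_E(K)>0$. By (2.2), one of these triples comes from a point of $E(K)$. This point is not 2-torsion, because the 2-torsion is defined over $\mathbb Q$. After renumbering, there are $u,v,w\in K^\times$ with
$$x-e_1=u^2,\qquad x-e_2=\alpha v^2,\qquad x-e_3=\alpha w^2.$$
Put $c=e_3-e_2=\alpha(v^2-w^2)$ and $\beta=\alpha(v+w)^2\ne0$. Then $c^2/\beta=\alpha(v-w)^2$, and so
$$(2u)^2=\beta+\frac{c^2}\beta+2(e_2+e_3-2e_1).$$

Let $\mathfrak p$ be a prime of $K$ not above $S$, so that $2c$ is a $\mathfrak p$-adic unit. If $v_{\mathfrak p}(\beta)<0$, then $(2u)^2/\beta\equiv1\pmod{\mathfrak p}$. If $v_{\mathfrak p}(\beta)>0$, then $(2u/c)^2\beta\equiv1\pmod{\mathfrak p}$. In both cases $\beta$ is a square in $K_{\mathfrak p}$.

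The primes above $S$ split in $K(\sqrt\alpha)=K(\sqrt\beta)$ by assumption. So every prime in the factorization of $(\beta)$ splits in this field. Hence $\kappa(\alpha)=\kappa(\beta)=1$, a contradiction. ∎

*Proof of Theorem 1.1(c).* Take $\phi$ and $\Sigma$ from Lemma 5.1. By (2.3), for $K\in\mathcal F_\Sigma$ the groups $\operatorname{Sel}^\circ_\phi(K)$ and $\operatorname{Sel}^\circ_{\hat\phi}(K)$ have the same order $s(K)$.

Let $n(K)$ be the number of $\alpha\in\operatorname{Sel}_0(K)$ with $\kappa(\alpha)=-1$. Since $\operatorname{Sel}_0(K)\subset\operatorname{Sel}^\circ_\phi(K)$, we have $n(K)\le s(K)-1$. We claim that
$$\tfrac23\,n(K)\le s(K)-2+\mathbf 1_{r_E(K)=0}.\tag{5.1}$$

- If $s(K)=1$, then $n(K)=0$, and $r_E(K)=0$ by (2.2).
- If $s(K)=2$, then $n(K)\le1$, and $n(K)=1$ implies $r_E(K)=0$ by Lemma 5.2.
- If $s(K)\ge4$, then $\frac23(s(K)-1)\le s(K)-2$.

Now sum (5.1) over $\mathcal F_\Sigma(X)$. By Theorem 4.1, the left side sums to $\gg X$. By Corollary 2.2, $\sum(s(K)-2)=o(X)$. Therefore $r_E(K)=0$ for $\gg X$ fields in $\mathcal F(X)$. ∎
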